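# Non-perturbative renormalization for lattice massive QED₄: the exponentially high cut-off

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study four-dimensional lattice QED with one Wilson fermion of mass $m$ and charge $\mathsf e$, coupled to a non-compact vector field of mass $M$. We construct the model whenever the lattice spacing $a$ satisfies $\mathsf e^2\big(1+\log\frac1{a\min(m,M)}\big)\le\varepsilon_0$, with $\varepsilon_0$ a universal constant. The cut-off may therefore exceed both masses by a factor exponentially large in $1/\mathsf e^2$. For a suitable bare fermion mass, the infinite-volume limit exists along a dyadic sequence of tori and has a mass gap of at least $c\min(m,M)$. The inverse photon propagator equals its one-loop value up to an error of two-loop size, which proves Landau's formula for the running charge in this regime. The main step is to show that, up to an exponentially small error, integrating out the fermions leaves a uniformly log-concave measure for the gauge field.

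## 1 Introduction and main result

Massive Quantum Electrodynamics in four dimensions has the formal Euclidean action

$$\int d^4x\,\Big(\tfrac14\sum_{\mu,\nu}F_{\mu\nu}^2+\tfrac{M^2}2\sum_\mu A_\mu^2+\sum_\mu\bar\psi\gamma_\mu(\partial_\mu+i\mathsf eA_\mu)\psi+m\bar\psi\psi\Big).\tag{1.1}$$

Its effective charge grows with the energy, so the interaction is not expected to survive the removal of the ultraviolet cut-off. The meaningful question is how high the cut-off can be. Fabbri, Mastropietro and Renzi [1] ask for a regularization with four properties:

- **a)** it preserves the Ward Identities;
- **b)** physical quantities do not feel the longitudinal part of the boson propagator;
- **c)** it formally reduces to (1.1) at long distances;
- **d)** it allows a cut-off exponentially large in the inverse coupling.

The gauge covariant lattice regularization with a Wilson term is designed to have the first three. Property **d)** is the non-perturbative counterpart of renormalizability. It concerns the regime

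$$m\ll M\ll a^{-1},\tag{1.2}$$

which is the one relevant to the electroweak theory. In [1] this regime is treated in two dimensions as a test case, and the four-dimensional problem is left open. In this paper we prove **d)** in four dimensions.

### 1.1 Previous results on QED₄

**Perturbative results.** QED₄ is renormalizable to all orders [2]. Summing the leading logarithms gives the formula of Landau, Abrikosov and Khalatnikov [3] for the charge at momentum $p$:

$$\frac1{\mathsf e^2(p)}\simeq\frac1{\mathsf e^2}+\frac1{6\pi^2}\log\frac1{a\max(|p|,m)}.\tag{1.3}$$

**Constructions with one heavy field.** The infrared problem has been analyzed for $m\sim a^{-1}$ [4, 5]. For $M\sim a^{-1}$, light fermions can be treated by convergent fermionic expansions; see [6], which also states the goal $\mathsf e^2|\log a|\le\varepsilon_0$. Those expansions require $\mathsf e^2/(aM)^2$ to be small. An upper bound on the renormalized charge was obtained in [7].

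**Related models.** In lower dimension the theory is super-renormalizable. See [1, 8] for $d=2$, and [9] for ultraviolet stability in $d=3$. The scaling in which the squared coupling times the logarithm of the cut-off is small has recently been studied for the four-dimensional Anderson model [10, 11]. There the random field has a prescribed Gaussian law, with no determinant.

### 1.2 The lattice massive QED₄

We use lattice units, so $m,M,p$ stand for $am,aM,ap$. We set $\lambda=\mathsf e^2>0$ and $m_*=\min(m,M)$. Positions carry the sup norm and momenta the Euclidean norm.

Let $\Lambda$ be a rectangular torus with even sides. The boson field $A$ is a real 1-form on $\Lambda$, $dA$ is its plaquette field, and $\mathcal C^{-1}=d^*d+M^2$. The Grassmann fields $\psi,\bar\psi$ have four components and are antiperiodic. With Hermitian Dirac matrices $\gamma_\mu$ and a real bare mass $m_0$, put

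$$(D\psi)_x=(m_0+4)\psi_x+\tfrac12\sum_\mu\Big[(\gamma_\mu-1)e^{i\mathsf eA_{\mu,x}}\psi_{x+e_\mu}-(\gamma_\mu+1)e^{-i\mathsf eA_{\mu,x-e_\mu}}\psi_{x-e_\mu}\Big],$$

$$\langle O\rangle_\Lambda=\frac1{Z_\Lambda}\int dA\,d\bar\psi\,d\psi\;O\;e^{-\frac12(A,\mathcal C^{-1}A)-(\bar\psi,D\psi)}.\tag{1.4}$$

This is the four-dimensional version of the model of [1], with no gauge-fixing term and no bare wave function renormalization. Since $\gamma_5D\gamma_5=D^*$, the determinant of $D$ is real. It need not be positive.

We write $\mathbb P$ for the Gaussian measure with covariance $\mathcal C$, and $\mathsf t_x$ for translations. A *local observable* is an even polynomial in finitely many Grassmann variables, whose coefficients are polynomially bounded functions of finitely many $A_{\mu,x}$.

The photon propagator is

$$\hat G_{\mu\nu}(p)=\sum_xe^{-ip\cdot(x+e_\mu/2-e_\nu/2)}\langle A_{\mu,x}A_{\nu,0}\rangle .$$

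At $\mathsf e=0$ its inverse is $M^2+t(p)$, where $t_{\mu\nu}(p)=|\hat p|^2\delta_{\mu\nu}-\hat p_\mu\hat p_\nu$ and $\hat p_\mu=2\sin(p_\mu/2)$.

Let $D_0$ be the free Wilson operator with mass $m$. Its symbol is $\hat D_0(k)=m+\sum_\mu(1-\cos k_\mu+i\gamma_\mu\sin k_\mu)$. With $S=\hat D_0^{-1}$, the non-interacting bubble is

$$\hat\Pi_{\mu\nu}(p)=\int_{[-\pi,\pi]^4}\frac{d^4k}{(2\pi)^4}\operatorname{tr}\Big[\partial_\mu\hat D_0(k)S(k+\tfrac p2)\partial_\nu\hat D_0(k)S(k-\tfrac p2)-\partial_\mu\partial_\nu\hat D_0(k)S(k)\Big].\tag{1.5}$$

### 1.3 The construction of the model

Given a block side $\ell$, let $N$ be the integer with $\ell^{-1}<\ell^Nm\le1$. The electron field smeared at its own length scale is denoted by $\Psi_y$. It is $\ell^{3N/2}$ times a gauge covariant average of $\psi$ over the cube of side $\ell^N$ centred at $\ell^Ny$. The phase $e^{-i\alpha_N(y,y')}$ makes $\Psi_y\bar\Psi_{y'}$ gauge invariant. Both are defined in Section 2.

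**Theorem 1.1.** *There exist $\varepsilon_0,c,C>0$ and an odd integer $\ell$ with the following property. Let $0<m,M\le1$ and*

$$\lambda\,\big(1+\log m_*^{-1}\big)\le\varepsilon_0,\tag{1.6}$$

*and put $\varepsilon=\lambda(1+\log m^{-1})$. Then there are a bare mass $m_0$, with $|m_0-m|\le C\lambda$, and an integer $L_0\le2/(\lambda m_*)$ such that the following hold.*

1. *On the cubic tori of side $2^nL_0$ one has $Z_\Lambda>0$, and $\langle O\rangle=\lim_{n\to\infty}\langle O\rangle_\Lambda$ exists for every local observable. Moreover*
$$|\langle O\;\mathsf t_xO'\rangle-\langle O\rangle\langle O'\rangle|\le C_{O,O'}\,e^{-cm_*|x|}.\tag{1.7}$$

2. *In this limit, for all $p\in[-\pi,\pi]^4$,*
$$\big|\hat G(p)^{-1}-M^2-t(p)-\lambda\hat\Pi(p)\big|\le C\lambda\varepsilon|p|^2+e^{-c/\lambda},\tag{1.8}$$
$$\Big|\hat\Pi(p)-\frac{t(p)}{6\pi^2}\log\frac1{\max(|p|,m)}\Big|\le C|p|^2.\tag{1.9}$$

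3. *Let the sides of $\Lambda$ be multiples of $L_0$, with $|\Lambda|\le e^{c/\lambda}$. There is a real gauge invariant function $V$ such that, for all $A,B,B'$,*
$$|\partial_B\partial_{B'}V(A)|\le C\varepsilon\,\|dB\|_2\|dB'\|_2.\tag{1.10}$$
*If $\mu$ is the probability measure proportional to $e^{-V}\mathbb P$, then*
$$\|e^{V}\det D-1\|_{L^2(\mu)}\le e^{-c/\lambda}.\tag{1.11}$$

4. *On the same tori, for $|y-y'|\le\frac12\ell^{-N}L_0$,*
$$\big|\langle\Psi_y\bar\Psi_{y'}e^{-i\alpha_N(y,y')}\rangle_\Lambda-S^0(y,y')\big|\le C\varepsilon\,e^{-c|y-y'|}+e^{-c/\lambda},\tag{1.12}$$
*where $S^0$ is the same correlation for a free fermion of mass $m$ on $\mathbb Z^4$.*

**Remark 1.2.**

**1)** In physical units, (1.6) reads $a^{-1}\le\min(m,M)\exp(\varepsilon_0/\mathsf e^2-1)$. This is property **d)**. It covers (1.2), and also the case $M\ll m$, where $M$ is an infrared regulator for ordinary QED.

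**2)** Equations (1.8) and (1.9) give (1.3) with an error $O(1)$ on the right side, for all $|p|\ge\lambda^{-1/2}e^{-c/2\lambda}$. This threshold is far below $m_*$. The error $\lambda\varepsilon$ has the size $\lambda^2\log m^{-1}$ of the two-loop term.

**3)** All estimates on $V$ involve only $dB$. This is how property **b)** enters: the non-decaying longitudinal part of $\mathcal C$ never appears.

**4)** The theorem does not cover $m=0$ or $M=0$, and it says nothing about the chiral anomaly. We have not estimated $\varepsilon_0$ numerically.

### 1.4 Sketch of the proof

We fix $A$ and integrate the fermions with the covariant block-spin transformation of [12, 9]. At scale $h$ this gives an effective Dirac operator. It is described by a block field strength $f_h$ and a gauge invariant kernel $w_h$. The transformation is defined only when both are small, so we truncate them. The truncated flow is defined for every $A$ and produces the function $V$.

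The kernel $w_h$ contains the relevant mass term, which one step multiplies by $\ell$ in the sup norm. In the norms $\|\cdot\|_2$ and $\|\cdot\|_1$, however, the step is a contraction. These are the norms that control the first and second derivatives with respect to $A$. Each scale then contributes $O(\lambda)\|dB\|_2^2$ to the Hessian of $V$, so $\mu$ is uniformly log-concave when $\lambda N$ is small.

Concentration of measure shows that each entry of $f_h$ and $w_h$ has fluctuations of order $\sqrt\lambda$. Only the mean of $w_h$ needs renormalization, and this fixes $m_0$. The truncation acts somewhere with probability at most $C|\Lambda|^2e^{-c/\lambda}$. One determinant inequality bounds the true weight of that event, so no large field expansion is needed.

This controls tori much larger than $1/m_*$. Reflection positivity then gives the infinite-volume limit. For that step we use the idea of iterating a ratio of partition functions under doubling of the sides. It comes from the work on the Haldane gap in [13] and its extension to higher dimensions in [14].

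**Organization of the paper.** Section 2 constructs the truncated flow, and Section 3 fixes the bare mass. Section 4 removes the truncation. Section 5 treats the photon propagator and Section 6 the infinite-volume limit. Section 7 completes the proof. The appendices concern free fermions.

## 2 The covariant multiscale

Constants $C_0,c_0,\kappa$ are absolute, and in particular independent of $\ell$. We choose, in this order, $\ell$ large, a truncation level $\delta$ small, a volume exponent $c_1$ small, and $\varepsilon_0$ small. Constants $C,c$ may depend on the first three choices.

By (1.6), any fixed power of $\lambda^{-1}$ or $m_*^{-1}$ multiplying $e^{-c/\lambda}$ can be absorbed by decreasing $c$. Note also that $\lambda(N+1)\le\varepsilon\le\varepsilon_0$.

Let $L_0$ be the least multiple of $16\ell^{N+1}$ above $1/(\lambda m_*)$. From now on the sides of all tori are multiples of $L_0$. Fields and kernels are regarded as periodic objects on $\mathbb Z^4$, and $\Lambda_h$ is the torus $\Lambda$ with sides divided by $\ell^h$.

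### 2.1 The free flow

Let $\square_y$ be the cube of side $\ell$ centred at $\ell y$, and put $(q\psi)_y=\ell^{-5/2}\sum_{x\in\square_y}\psi_x$. Then $qq^*=\ell^{-1}$. For $h<N$ define

$$T_h=D_h+q^*q,\qquad D_{h+1}=1-qT_h^{-1}q^*,\qquad\text{so that}\qquad D_{h+1}^{-1}=1+qD_h^{-1}q^*.\tag{2.1}$$

At the last scale we replace $q$ by $0$, so $T_N=D_N$. We also put $b_h=\sum_{0\le j<h}\ell^{-j}$.

Expand a matrix kernel as $w(x,x')=\sum_Iw_I(x,x')\gamma_I$, where the $\gamma_I$ are the 16 ordered products of Dirac matrices. The *coordinates* of $w$ are the real and imaginary parts of $e^{\kappa|x-x'|}w_I(x,x')$. The coordinates of a 2-form are its values. The norm $\|\cdot\|_p$ is the $p$-norm of the coordinates, counted modulo periods.

The hypercubic group acts on points and, by automorphisms, on the $\gamma_\mu$. *Conjugation* replaces each $w_I$ by its complex conjugate. These operations permute the coordinates up to signs. A kernel is *symmetric* if it is invariant under them and under translations. Its symbol is $\hat w(p)=\sum_ze^{ip\cdot z}w(0,z)$.

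**Lemma 2.1.** *There is an absolute $\kappa>0$ such that the following hold for odd $\ell>20$ and $0\le h\le N$.*

*(a) $|D_h(x,x')|\le C_0e^{-10\kappa|x-x'|}$. Moreover $T_h=e^{Y_h}$, where $Y_h$ has the symmetries of $T_h$ and $|Y_h(x,x')|\le Ce^{-10\kappa|x-x'|/\ell}$. On every torus $\det T_h>0$.*

*(b) For $h<N$ let $H^0=T_h^{-1}q^*$ and $\bar H^0=qT_h^{-1}$. The function*
$$g_y(x)=e^{10\kappa|x/\ell-y|}\big(|H^0(x,y)|+|\bar H^0(y,x)|\big)$$
*satisfies $\sum_xg_y(x)^4\le C_0\ell^{-2}$. If $r$ is translation invariant and $\hat r(p)=O(|p|^2)$, then $\|\bar H^0rH^0\|_\infty\le C_0\ell^{-1}\|r\|_\infty$.*

*(c) Let $D_h+w_h[\zeta,\tau]$ be the result of $h$ steps of (2.1) started from $(1+\zeta)D_0+\ell^{-h}\tau$. It extends holomorphically to $|\zeta|,|\tau|\le c_0$, with $\|w_h[\zeta,\tau]\|_\infty\le C_0(|\zeta|+|\tau|)$. Symmetric kernels in a ball of absolute radius have a decomposition*
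$$w=w_h[\zeta,\tau]+r,\qquad\zeta,\tau\in\mathbb R,\quad\hat r(p)=O(|p|^2).$$
*The map $w\mapsto(\zeta,\tau,r)$ is $C_0$-Lipschitz for $\|\cdot\|_\infty$ and sends $w_h[\zeta,\tau]$ to $(\zeta,\tau,0)$.*

The proof is in Appendix A.

### 2.2 Block gauge fields and twisted products

For a real 1-form $\alpha$, the block field is the usual average of straight line integrals [15]:

$$\alpha'_{\mu,y}=\ell^{-4}\sum_{x\in\square_y}\sum_{0\le s<\ell}\alpha_{\mu,x+se_\mu}.$$

Each value of $d\alpha'$ is an average of fluxes through squares of side $\ell$. Hence $d\alpha'=\mathcal Q\,d\alpha$, where $\mathcal Q$ has non-negative entries, row sums $\ell^2$ and column sums $\ell^{-2}$. By the Schur test,

$$\|\mathcal Qf\|_2\le\|f\|_2.\tag{2.2}$$

We next define antisymmetric phases $\alpha(\xi,\xi')$ on the disjoint union of the fine and the coarse lattice. The coarse point $y$ is placed at $\ell y$.

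- For fine points, $\alpha(x,x')$ is the mean of the integrals of $\alpha$ along the $4!$ paths from $x$ to $x'$ that change one coordinate after another.
- For coarse points we use the same definition with $\alpha'$.
- For a coarse and a fine point, $\alpha(y,x)=\ell^{-4}\sum_{u\in\square_y}\alpha(u,x)$.

The linear functional $\alpha(\xi,\xi')+\alpha(\xi',\xi'')-\alpha(\xi,\xi'')$ vanishes on gradients. It involves only links within distance $2\ell$ of the smallest box containing the three points. In the axial gauge on this region it takes the form

$$\phi_f(\xi,\xi',\xi'')=\sum_{\mathsf p}c_{\mathsf p}(\xi,\xi',\xi'')f(\mathsf p),\qquad f=d\alpha,\qquad\sum_{\mathsf p}|c_{\mathsf p}|\le C\big(1+d(\xi,\xi',\xi'')\big)^2.\tag{2.3}$$

Here and below, $d(\cdots)$ is the diameter, in units of $\ell$, of all points occurring in the arguments.

We make the coefficients covariant under block translations and the hypercubic group. To do so, choose one triple in each orbit and average over its stabilizer. Formula (2.3) then defines $\phi_f$ for every real 2-form $f$, closed or not.

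As in gauge invariant magnetic perturbation theory [16], set

$$u^\alpha(\xi,\xi')=e^{i\alpha(\xi,\xi')}u(\xi,\xi'),\qquad(u\star v)(\xi,\xi'')=\sum_{\xi'}e^{i\phi_f(\xi,\xi',\xi'')}u(\xi,\xi')v(\xi',\xi'').$$

Repeated products are bracketed from the left. If $f=d\alpha$, then $u^\alpha v^\alpha=(u\star v)^\alpha$.

### 2.3 The single-scale map

For $X=(f,w)$ define

$$U=\sum_{n\ge0}\frac{(-Y_h)^{\star n}}{n!},\qquad E=(D_h+w+q^*\star q)\star U-1,\qquad\Gamma=U\star\sum_{n\ge0}(-E)^{\star n},$$

$$H=\Gamma\star q^*,\qquad\bar H=q\star\Gamma,\qquad R_h(X)=1-q\star H-D_{h+1},\tag{2.4}$$

$$v_h(X;x)=-\operatorname{Re}\operatorname{tr}\Big[Y_h-\sum_{n\ge1}\tfrac1n(-E)^{\star n}\Big](x,x).$$

At $h=N$ we have $q=0$, and $R_N$ is not used.

To interpret these formulas, let $f=d\alpha$ and $\mathsf T=(D_h+w)^\alpha+(q^\alpha)^*q^\alpha$. Then $\mathsf T=(1+E^\alpha)\exp(Y_h^\alpha)$ and $\Gamma^\alpha=\mathsf T^{-1}$. Thus $R_h$ is the step (2.1) in the field $\alpha$, and $-v_h$ is the density of $\log|\det\mathsf T|$. By Lemma 2.1(c) and analytic continuation, for $|\zeta|,|\tau|\le c$,

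$$R_h(0,w_h[\zeta,\tau])=w_{h+1}[\zeta,\ell\tau].\tag{2.5}$$

**Proposition 2.2.** *For $\ell$ large and then $\delta$ small, the series converge for $\|X\|_\infty\le\delta$, and the following hold uniformly in $h$.*

*(i) Let $F_i$ be a coordinate of $R_h$, a value of $v_h$, or an entry of $\Gamma$, $H$ or $\bar H$. Its derivatives with respect to the coordinates of $X$ satisfy*
$$|\partial_{j_1}\cdots\partial_{j_n}F_i|\le Ce^{-4\kappa d(i,j_1,\dots,j_n)},\qquad0\le n\le4.\tag{2.6}$$

*(ii) The Jacobian of $R_h$ with respect to $w$ is bounded entrywise by a matrix $P(i,j)\ge ce^{-3\kappa d(i,j)}$ that does not depend on $X$. The matrix $e^{\kappa d(i,j)}P(i,j)$ has operator norm at most $1/4$ for both $\|\cdot\|_1$ and $\|\cdot\|_2$.*

*(iii) $\sum_y(|H(x,y)|+|\bar H(y,x)|)\le1/2$.*

*Proof.* Say that a kernel depending on $X$ has *rate* $s$ if it obeys (2.6) with $s$ in place of $4\kappa$.

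A product of $r$ kernels is a sum over paths $\xi_0,\dots,\xi_r$, with total phase $\sum_a\phi_f(\xi_0,\xi_a,\xi_{a+1})$. By (2.3), the absolute values of the coefficients of this phase sum to at most $Cr(1+d(\xi_0,\dots,\xi_r))^2$. They are supported near the smallest box containing the path.

Suppose the factors have rate $s$, and let $s'<s$. Each derivative falls on a factor or on the phase. Half of the spare decay $s-s'$ absorbs the powers of the diameter, and the other half controls the sum over paths. So the product has rate $s'$, with constant $C^r$. If the undifferentiated factors obey their bound with a small constant $\theta$, the constant improves to $Cr^8(C\theta)^{\max(r-4,0)}$.

For $\|X\|_\infty\le1$, the kernels $Y_h,D_h,D_{h+1},q,w$ have rate $10\kappa$. Hence $U$ and $E$ have rate $9\kappa$. Since $E=0$ at $X=0$,

$$|E(x,x')|\le C\|X\|_\infty e^{-8\kappa d(x,x')}.\tag{2.7}$$

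The series in $E$ therefore converge on a ball $\|X\|_\infty\le\delta_0(\ell)$, and all kernels in (2.4) have rate $5\kappa$ there. This proves (i), with constants independent of $\delta\le\delta_0$.

At $X=0$ the derivative of $R_h$ is $w\mapsto\bar H^0wH^0$. Let $i$ be a coordinate at $(y,y')$ and $j$ a coordinate at $(x,x')$. Since $\ell>20$, the corresponding entry is at most

$$P^0(i,j)=C_0\,g_y(x)g_{y'}(x')\,e^{-\kappa|x-x'|/2}\,e^{-9\kappa d(i,j)}.$$

We have $g_y\le C_0\ell^{-1/2}$ and $\sum_ie^{-8\kappa d(i,j)}\le C_0$. So $e^{\kappa d}P^0$ has norm at most $C_0/\ell$ for $\|\cdot\|_1$. By Cauchy–Schwarz and Lemma 2.1(b),

$$\Big|\sum_je^{\kappa d(i,j)}P^0(i,j)u_j\Big|^2\le C_0\ell^{-2}\sum_je^{-16\kappa d(i,j)}u_j^2.$$

Summing over $i$ gives the same bound for $\|\cdot\|_2$.

By (i) we may take $P=P^0+C\delta e^{-3\kappa d}$. Then (ii) follows by choosing $\ell$ and then $\delta$. In the same way, the sum in (iii) is at most $C_0\ell^{-1/2}+C\delta$. ∎

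### 2.4 The truncated flow

Fix a smooth odd function $\vartheta$ with $\vartheta(t)=t$ for $|t|\le\delta/2$, $|\vartheta|\le\delta$ and $0\le\vartheta'\le1$. It acts on $X$ coordinate by coordinate. Parts (i) and (ii) of Proposition 2.2 hold for the maps composed with $\vartheta$, now for all $X$.

For every $A$ and $m_0$ define

$$\alpha_0=\mathsf eA,\qquad\alpha_{h+1}=\alpha_h',\qquad f_h=d\alpha_h,\qquad X_h=(f_h,w_h),$$

$$w_0=(m_0-m)\,1,\qquad w_{h+1}=R_h(\vartheta X_h),\tag{2.8}$$

$$V_h=\sum_{x\in\Lambda_h}v_h(\vartheta X_h;x),\qquad V=\frac1{|\Lambda|}\sum_{z\in\Lambda}\sum_{h=0}^NV_h\circ\mathsf t_z.$$

We also put $\mathsf q_h=q^{\alpha_h}$, $\mathbf q_h=\mathsf q_{h-1}\cdots\mathsf q_0$ and $\Psi=\mathbf q_N\psi$, $\bar\Psi=\bar\psi\,\mathbf q_N^*$.

The function $V$ depends only on $dA$, is translation invariant, and satisfies $|V|\le C|\Lambda|$. On cubic tori it is invariant under the hypercubic group. Changing $A$ to $-A$ conjugates every $w_h$, so $V$ is even.

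Let $\omega$ be a weight on $\Lambda$ such that $\log\omega$ is $\kappa m/\ell$-Lipschitz. It multiplies a coordinate of scale $h$ based at $x$ by $\omega(\ell^hx)$.

**Proposition 2.3.** *For all $A$, $m_0$, $B$, $B'$,*

$$\|\omega\,\partial_BX_h\|_2\le C\sqrt\lambda\,\|\omega\,dB\|_2,\tag{2.9}$$

$$\|\partial_B\partial_{B'}w_h\|_1+|\partial_B\partial_{B'}V_h|\le C\lambda\,\|\omega\,dB\|_2\|\omega^{-1}dB'\|_2.\tag{2.10}$$

*The same bounds hold for any initial kernel $w_0$ independent of $A$.*

*Proof.* We have $\partial_Bf_h=\mathsf e\,\mathcal Q^hdB$, and $\mathcal Q^h$ has range at most $2\ell^h$. So (2.2) gives (2.9) for $f_h$.

In each step, the weights at two indices $i,j$ have ratio at most $e^{\kappa d(i,j)}$. The chain rule and Proposition 2.2 give

$$\|\omega\,\partial_Bw_{h+1}\|_2\le\tfrac14\|\omega\,\partial_Bw_h\|_2+C\|\omega\,\partial_Bf_h\|_2,$$

$$\|\partial_B\partial_{B'}w_{h+1}\|_1\le\tfrac14\|\partial_B\partial_{B'}w_h\|_1+C\|\omega\,\partial_BX_h\|_2\|\omega^{-1}\partial_{B'}X_h\|_2.$$

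The last right side, with $C$ in place of $1/4$, also bounds $|\partial_B\partial_{B'}V_h|$. The claim follows by induction. ∎

Summing (2.10) over $h$ proves (1.10). For $\varepsilon_0$ small, the action $\mathcal S=\frac12(A,\mathcal C^{-1}A)+V$ of $\mu$ therefore satisfies $\operatorname{Hess}\mathcal S\ge\frac12\mathcal C^{-1}$.

We write $\mathbb E$ for expectation with respect to $\mu$, and use two standard consequences of this convexity [17, 18]. First, if $|F(A)-F(A')|\le\sigma\|d(A-A')\|_2$, then

$$\operatorname{Var}F\le2\sigma^2,\qquad\mu(|F-\mathbb EF|>t)\le2e^{-t^2/4\sigma^2}.\tag{2.11}$$

By (2.9), this applies to every coordinate of every $X_h$, with $\sigma=C\sqrt\lambda$. Second, the Cramér–Rao and Brascamp–Lieb inequalities bound the covariance $G_\mu$ of $A$:

$$(\mathbb E\operatorname{Hess}\mathcal S)^{-1}\le G_\mu\le\mathbb E\big[(\operatorname{Hess}\mathcal S)^{-1}\big].\tag{2.12}$$

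## 3 The relevant and marginal terms

Put $\bar w_h=\mathbb Ew_h$. This kernel is translation invariant, and $\mathbb Ef_h=0$. Let $\Lambda_\circ$ be the cubic torus of side $L_0$. On $\Lambda_\circ$ the kernel $\bar w_h$ is symmetric.

### 3.1 The choice of the bare mass

**Proposition 3.1.** *There are $m_0$, with $|m_0-m|\le C\lambda$, and real numbers $\zeta_h$ such that, on $\Lambda_\circ$,*

$$\zeta_0=0,\qquad|\zeta_{h+1}-\zeta_h|\le C\lambda,\qquad\|\bar w_h-w_h[\zeta_h,0]\|_\infty\le C\lambda.\tag{3.1}$$

*Proof.* Expand $R_h(\vartheta X_h)$ to second order around $\mathbb EX_h$. The linear term has mean zero. By (2.6) and (2.11), for every $m_0$,

$$\|\bar w_{h+1}-R_h(0,\vartheta\bar w_h)\|_\infty\le C\lambda.\tag{3.2}$$

As long as $\bar w_h$ is small, write $\bar w_h=w_h[\zeta_h,\tau_h]+r_h$ as in Lemma 2.1(c). Initially $\zeta_0=0$, $r_0=0$ and $\tau_0=m_0-m$. All these quantities are continuous in $m_0$.

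Suppose that, for a constant $C_1$ to be chosen,

$$|\zeta_h|\le C_1\lambda h,\qquad|\tau_h|\le C_1\lambda,\qquad\|r_h\|_\infty\le C_1\lambda.\tag{3.3}$$

Then $\|\bar w_h\|_\infty\le CC_1\varepsilon_0$, so $\vartheta\bar w_h=\bar w_h$. By (2.5) and (2.6),

$$R_h(0,\bar w_h)=w_{h+1}[\zeta_h,\ell\tau_h]+\bar H^0r_hH^0+O(C_1\varepsilon_0\|r_h\|_\infty).$$

Lemma 2.1(b), (c) and (3.2) now give

$$|\zeta_{h+1}-\zeta_h|+|\tau_{h+1}-\ell\tau_h|+\|r_{h+1}\|_\infty\le\Big(\frac{C_0}\ell+CC_1\varepsilon_0\Big)\|r_h\|_\infty+C\lambda\le C_1\lambda.\tag{3.4}$$

The last inequality holds if $\ell$ and $C_1$ are large and $\varepsilon_0$ is small. So (3.3) propagates, provided that $\tau_{h+1}$ lies in $I=[-C_1\lambda,C_1\lambda]$.

Assume that $I_h$ is a closed interval of values of $\tau_0$ on which (3.3) holds up to scale $h$, and that $\tau_h(I_h)=I$. This is true for $I_0=I$. By (3.4), $\tau_{h+1}(I_h)$ contains $I$. By continuity there is a closed subinterval $I_{h+1}$ with $\tau_{h+1}(I_{h+1})=I$. Any $\tau_0\in I_N$ gives (3.1). ∎

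This value of $m_0$ is used from now on, on every torus.

### 3.2 The change of volume

**Lemma 3.2.** *When $\Lambda$ is replaced by $\Lambda_\circ$, the coordinates of $\bar w_h$ and the quantity $|\Lambda|^{-1}\log\int e^{-V}d\mathbb P$ change by at most $e^{-c/\lambda}$. In particular (3.1) holds on every torus, and $\|\bar w_h\|_\infty\le C\varepsilon$.*

*Proof.* For $0\le t\le1$ let $\mathcal S_t=\frac12(A,\mathcal C^{-1}A)+tV$. Consider the Langevin diffusion with drift $-\nabla\mathcal S_t$ and invariant measure proportional to $e^{-\mathcal S_t}$. Run it from $0$ on both tori.

Lift the process $A'$ on $\Lambda_\circ$ periodically to $\Lambda$. By (2.8) and translation invariance, it has the same drift as the process $A$ on $\Lambda$. Let the two Brownian noises agree on the fundamental cube of $\Lambda_\circ$ centred at $0$.

Put $\omega(x)=e^{-\eta\operatorname{dist}(x,0)}$ with $\eta=cm_*$, and let $u=A-A'$ and $B=\omega u$. Both $\omega\,du$ and $\omega^{-1}d(\omega^2u)$ differ from $dB$ by at most $C\eta\|B\|_2$ in norm. By (2.10), if $c$ is small,

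$$\operatorname{Hess}\mathcal S_t(u,\omega^2u)\ge(M^2-C\eta^2)\|B\|_2^2\ge\tfrac12M^2\|B\|_2^2.$$

By Itô's formula, the mean $y(s)$ of $\|\omega u\|_2^2$ at time $s$ satisfies $y'\le-M^2y+C\eta^{-4}e^{-\eta L_0/2}$. Letting $s\to\infty$ gives a coupling of the two invariant measures under which $\|\omega(A-A')\|_2^2$ has mean at most $e^{-c/\lambda}$.

By (2.9) and (2.6), the coordinates of $w_h$ based at $0$ and the values $v_h(\vartheta X_h;x)$, $x\in\square_0$, are $C$-Lipschitz for $\|\omega\,\cdot\|_2$. Their means on the two tori therefore differ by at most $e^{-c/\lambda}$. By translation invariance, the same holds for all coordinates of $w_h$ and for $V/|\Lambda|$. Taking $t=1$ gives the first claim, and integrating over $t$ gives the second. ∎

## 4 The complete determinant

In this section $|\Lambda|\le e^{c_1/\lambda}$. We take $c_1$ small enough that factors $|\Lambda|^2$ can be absorbed in the errors $e^{-c/\lambda}$ below. The amount of truncation is measured by

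$$\beta=\sum_{h=0}^N\beta_h,\qquad\beta_h=\|X_h-\vartheta X_h\|_1.$$

**Lemma 4.1.** *For every $A$, the determinant of $D$ and each entry of $(\det D)\,\mathbf q_ND^{-1}\mathbf q_N^*$ are bounded in modulus by $C\exp(-\sum_hV_h+C\beta)$. If $\beta=0$, then*

$$\det D=\exp\Big(-\sum_hV_h+O(e^{-c/\lambda})\Big).\tag{4.1}$$

*Proof.* Periodic kernels act on antiperiodic functions and so define finite matrices. This correspondence preserves products. Let $|\cdot|_1$ be the sum of the norms of the $4\times4$ entries of such a matrix. At scale $h$, write $\approx$ for equality up to $C\beta_h$ in this norm.

Evaluate $E,H,\bar H$ at $\vartheta X_h$, and put

$$\mathsf D_h=(D_h+w_h)^{\alpha_h},\qquad\mathsf T_h=(1+E^{\alpha_h})\exp(Y_h^{\alpha_h}),\qquad\mathsf H_h=H^{\alpha_h},\qquad\bar{\mathsf H}_h=\bar H^{\alpha_h}.$$

Note that $\mathsf D_0=D$. By (2.7), $\mathsf T_h$ is invertible for every $A$. These matrices and $\mathsf T_h^{-1}$ have bounded row and column sums.

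*One scale.* Matrix products involve the phases $\phi_{f_h}$, whereas (2.8) uses $\phi_{\vartheta f_h}$. The path estimates in the proof of Proposition 2.2 hold for any real 2-form in the phases, as long as the small factor $E$ is held fixed. Differentiating the phases along the segment from $\vartheta f_h$ to $f_h$ shows that the replacement costs at most $C\beta_h$ in each product or series. Replacing $\vartheta w_h$ by $w_h$ has the same cost. Hence, with $\mathsf q_N=0$,

$$\mathsf T_h\approx\mathsf D_h+\mathsf q_h^*\mathsf q_h,\qquad\mathsf H_h\approx\mathsf T_h^{-1}\mathsf q_h^*,\qquad\bar{\mathsf H}_h\approx\mathsf q_h\mathsf T_h^{-1},\qquad\mathsf D_{h+1}\approx1-\mathsf q_h\mathsf T_h^{-1}\mathsf q_h^*,\tag{4.2}$$

the last three for $h<N$. In the same way,

$$\log|\det\mathsf T_h|=-V_h+O(\beta_h)+O(e^{-c/\lambda}).\tag{4.3}$$

The last error comes from terms in the trace that join a point to a different periodic copy of itself. Such copies are at distance at least $\ell^{-h}L_0\ge1/\lambda$.

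*All scales.* On fields $(\psi_0,\dots,\psi_N)$, let $\mathcal D$ be the matrix of the form

$$(\psi_0,D\psi_0)+\sum_{h<N}\|\psi_{h+1}-\mathsf q_h\psi_h\|^2.$$

A triangular change of variables shows that $\det\mathcal D=\det D$, and that the $(N,N)$ block of $\mathcal D^{-1}$ is $b_N+\mathbf q_ND^{-1}\mathbf q_N^*$.

The matrix $\mathcal D$ is the sum of $\mathsf D_N\approx\mathsf T_N$, acting on $\psi_N$, and of the following blocks, acting on $(\psi_h,\psi_{h+1})$:

$$\begin{pmatrix}\mathsf D_h+\mathsf q_h^*\mathsf q_h&-\mathsf q_h^*\\-\mathsf q_h&1-\mathsf D_{h+1}\end{pmatrix}\approx\begin{pmatrix}1\\-\bar{\mathsf H}_h\end{pmatrix}\mathsf T_h\begin{pmatrix}1&-\mathsf H_h\end{pmatrix}.$$

Here we used (4.2). It follows that

$$\mathcal D=(1-\bar{\mathbf H})\,\mathbf T\,(1-\mathbf H)+\mathcal K,\qquad|\mathcal K|_1\le C\beta.$$

In this formula $\mathbf T=\bigoplus_h\mathsf T_h$, and $\mathbf H,\bar{\mathbf H}$ are strictly triangular with blocks $\mathsf H_h,\bar{\mathsf H}_h$.

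By Proposition 2.2(iii), multiplication by $\mathbf H$ on the right, or by $\bar{\mathbf H}$ on the left, at least halves $|\cdot|_1$. Hence

$$\mathcal J=\mathbf T^{-1}(1-\bar{\mathbf H})^{-1}\mathcal K(1-\mathbf H)^{-1}$$

has trace norm at most $C\beta$, uniformly in $N$. Therefore

$$|\det D|=|\det\mathbf T|\,|\det(1+\mathcal J)|\le|\det\mathbf T|\,e^{C\beta}.$$

With (4.3), this is the bound on $\det D$. A cofactor of $\mathcal D$ is the change in $\det\mathcal D$ when one entry is increased by $1$. That change increases $|\mathcal K|_1$ by at most $1$, so the cofactors obey the same bound.

If $\beta=0$, then $\det D=\prod_h\det\mathsf T_h$, and only the sign remains to be found. By induction, (4.2) gives $\gamma_5w_h\gamma_5=w_h^*$. Replace $(\alpha_h,w_h)$ by $(t\alpha_h,tw_h)$ with $0\le t\le1$. Along this path $\det\mathsf T_h$ is real and non-zero. At $t=0$ it is positive by Lemma 2.1(a). ∎

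Let $\mathcal G$ be the set of fields $A$ such that $\|X_h(\mathsf t_zA)\|_\infty\le\delta/4$ for all $h$ and $z$.

**Proposition 4.2.** *We have $\mu(\mathcal G^c)\le e^{-c/\lambda}$, and $e^V\det D=1+O(e^{-c/\lambda})$ on $\mathcal G$. If $F$ is $\det D$ or an entry of $(\det D)\,\mathbf q_ND^{-1}\mathbf q_N^*$, then*

$$\|1_{\mathcal G^c}\,e^VF\|_{L^2(\mu)}\le e^{-c/\lambda}.$$

*Proof.* By (2.6) with $n=0$, a coordinate of $w_h$ can exceed $\delta/4$ only if its two points are within distance $C$. So at most $C|\Lambda|^2$ conditions in the definition of $\mathcal G$ can fail. All means are at most $\delta/8$ in modulus by Lemma 3.2. The first claim now follows from (2.11).

Put $\varrho(A)=\inf_{A'\in\mathcal G}\|d(A-A')\|_2$. This function vanishes with probability at least $1/2$. Hence (2.11) gives $\mathbb E\varrho\le2$ and then $\mathbb Ee^{\varrho^2/16}\le C$.

If $|t'|\le\delta/4$, then $|t-\vartheta(t)|\le\delta^{-1}(t-t')^2$. By (2.9) we obtain

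$$\beta\le C\lambda(N+1)\varrho^2\le C\varepsilon\varrho^2.$$

Again by (2.9), $\beta$ vanishes on all translates of $A$ if $\varrho(A)\le1$.

Since $\det D$ is translation invariant, (4.1) shows that $W=V-\sum_hV_h$ is $O(e^{-c/\lambda})$ on $\{\varrho\le1\}$. This proves the claim on $\mathcal G$.

The Hessian of $W$ obeys (1.10). Taylor's formula on unit balls gives $|\partial_BW|\le3\|dB\|_2$ at points of $\mathcal G$. Hence $|W|\le1+3\varrho+C\varepsilon\varrho^2$ everywhere. Lemma 4.1 now yields

$$|e^VF|\le C\exp(3\varrho+C\varepsilon\varrho^2).$$

For $\varepsilon_0$ small the right side is bounded in $L^4(\mu)$. Hölder's inequality completes the proof. ∎

## 5 The photon propagator

Let $\mathcal H=\operatorname{Hess}V$, and let $\Pi$ be the bilinear form with symbol (1.5).

**Lemma 5.1.** *On every torus,*

$$|(\mathbb E\mathcal H-\lambda\Pi)(B,B')|\le C\lambda\varepsilon\,\|dB\|_2\|dB'\|_2,\tag{5.1}$$

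$$\mathbb E\sup_{\|dB'\|_2\le1}|(\mathcal H-\mathbb E\mathcal H)(B,B')|^2\le C\lambda\varepsilon^2\,\|dB\|_2^2.\tag{5.2}$$

*Proof.* Both bounds survive averaging over translations, so we may replace $V$ by $\sum_hV_h$. Bilinear forms are measured relative to $\|dB\|_2\|dB'\|_2$.

Let $V_h^\zeta$ be the function $V_h$ for the flow started from $w_0=\zeta D_0$, and let $\mathcal H_h[\zeta]$ be its Hessian at $A=0$. We first compare $\operatorname{Hess}V_h$ with $\mathcal H_h[\zeta_h]$, and then sum over $h$.

*A single scale.* Regard $V_h$ as a function of independent variables $f_0,\dots,f_h$. Fix $j,j'\le h$ and put $s=h-\min(j,j')+1$.

The chain rule writes each entry of $\partial^2V_h/\partial f_j\partial f_{j'}$ as a sum of products of at most $2s$ factors. In each product, two chains of first derivatives start at scales $j$ and $j'$ and meet in a second derivative at some scale $n$. A third chain continues to scale $h$.

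Each factor $g$ is bounded by a deterministic number $\mathsf g$. We take $\mathsf g=P$ for first derivatives of $R$ with respect to $w$, and $\mathsf g=Ce^{-3\kappa d}$ otherwise.

Replacing every $g$ by $\mathsf g$ gives a matrix with non-negative entries. Its operator norm for $\|\cdot\|_2$ is at most

$$C\sum_{n=\max(j,j')}^h4^{-(n-j)}\,4^{-(n-j')}\,4^{-(h-n)}\le C4^{-s}.\tag{5.3}$$

Here Proposition 2.2(ii) is used with $\|\cdot\|_2$ on the first two chains and with $\|\cdot\|_1$ on the third.

For a factor of scale $n'$, let $g^0$ be its value at $(0,w_{n'}[\zeta_h,0])$. By (2.5), replacing every $g$ by $g^0$ produces $\mathcal H_h[\zeta_h]$.

By (3.1) and (2.11), each coordinate of $X_{n'}-(0,w_{n'}[\zeta_h,0])$ has mean $O(s\lambda)$ and $L^2(\mu)$ norm $O(s\sqrt\lambda)$. By (2.6) and the lower bound on $P$, the suprema of the first and second derivatives of $g$ sum to at most $C\mathsf g$. Thus

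$$\|g-g^0\|_{L^2(\mu)}\le Cs\sqrt\lambda\,\mathsf g,\qquad|\mathbb E(g-g^0)|\le Cs^2\lambda\,\mathsf g.$$

Telescoping once gives the first of the next two bounds. Telescoping twice and using Cauchy–Schwarz gives the second:

$$\Big\|\prod g-\prod g^0\Big\|_{L^2(\mu)}\le Cs^2\sqrt\lambda\prod\mathsf g,\qquad\Big|\mathbb E\prod g-\prod g^0\Big|\le Cs^4\lambda\prod\mathsf g.$$

Now insert $\partial_Bf_j=\mathsf e\mathcal Q^jdB$. Use (2.2), (5.3) and Minkowski's inequality, and sum over $j,j'$. The result is

$$\mathbb E\operatorname{Hess}V_h-\mathcal H_h[\zeta_h]=O(\lambda^2),$$

$$\Big\|\sup_{\|dB'\|_2\le1}\big|(\operatorname{Hess}V_h-\mathcal H_h[\zeta_h])(B,B')\big|\Big\|_{L^2(\mu)}\le C\lambda^{3/2}\|dB\|_2.$$

Summing over $h$ proves (5.2). It also reduces (5.1) to the estimate $\sum_h\mathcal H_h[\zeta_h]=\lambda\Pi+O(\lambda\varepsilon)$.

*Cancellation of the wave function renormalization.* For $A$ and $\zeta$ small, the flow started from $w_0=\zeta D_0$ is not truncated. For $n\le N$, (2.1) and (4.2) give

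$$\prod_{h<n}\det\mathsf T_h=\det\big((1+\zeta)D_0^{\alpha_0}\big)\,\det\mathsf D_n^{-1},\qquad\mathsf D_n^{-1}=b_n+(1+\zeta)^{-1}\mathbf q_n(D_0^{\alpha_0})^{-1}\mathbf q_n^*.$$

Applying $(1+\zeta)\partial_\zeta$ to the logarithm of the product gives a constant plus $b_n\operatorname{Tr}\mathsf D_n$.

Use this identity, integrated in $\zeta$, on larger and larger covers of $\Lambda$, and divide by the degree of the cover. The terms joining different periodic copies disappear in the limit. We obtain

$$(1+\zeta)\,\partial_\zeta\sum_{h<n}V_h^\zeta=\text{const}-b_n\sum_{y\in\Lambda_n}\operatorname{Re}\operatorname{tr}w_n(y,y).\tag{5.4}$$

By (2.10), the partial sums $\Sigma_n[\zeta]=\sum_{h<n}\mathcal H_h[\zeta]$ are therefore $C\lambda$-Lipschitz in $\zeta$, uniformly in $n\le N$.

The full sum $\sum_{h\le N}V_h^\zeta$ is the corresponding limit of $-\log\det((1+\zeta)D_0^{\alpha_0})$. Since $m>0$, these normalized functions are holomorphic and uniformly bounded near $A=0$, so their Hessians converge. The limit is the integral (1.5). Thus $\Sigma_{N+1}[\zeta]=\lambda\Pi$ for every $\zeta$.

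Summation by parts and (3.1) now give

$$\sum_{h=0}^N\mathcal H_h[\zeta_h]=\lambda\Pi+\sum_{n=1}^N\big(\Sigma_n[\zeta_{n-1}]-\Sigma_n[\zeta_n]\big)=\lambda\Pi+O(N\lambda^2).\qquad∎$$

**Corollary 5.2.** *On every torus, $|(B,(G_\mu^{-1}-\mathcal C^{-1}-\lambda\Pi)B)|\le C\lambda\varepsilon\|dB\|_2^2$.*

*Proof.* Put $\mathcal N=\mathcal C^{-1}+\mathbb E\mathcal H$ and $\mathcal H'=\mathcal H-\mathbb E\mathcal H$. The resolvent identity gives

$$\mathbb E(\mathcal N+\mathcal H')^{-1}=\mathcal N^{-1}(\mathcal N+\mathcal R)\mathcal N^{-1},\qquad\mathcal R=\mathbb E\big[\mathcal H'(\mathcal N+\mathcal H')^{-1}\mathcal H'\big].$$

Since $\mathcal N+\mathcal H'\ge\frac12\mathcal C^{-1}$, (5.2) gives $0\le(B,\mathcal RB)\le C\lambda\varepsilon^2\|dB\|_2^2$. By (2.12),

$$\mathcal N\ge G_\mu^{-1}\ge\mathcal N(\mathcal N+\mathcal R)^{-1}\mathcal N\ge\mathcal N-\mathcal R.$$

Now apply (5.1). ∎

## 6 The infinite-volume limit

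We return to the original integral (1.4), and put $L_n=2^nL_0$.

### 6.1 The transfer operator

Choose any coordinate direction as time. Let $\Theta$ be the reflection in a plane of half-integer time. It is antilinear, reverses the order of Grassmann variables, and satisfies $\Theta\psi_x=\bar\psi_{\theta x}\gamma_0$ and $\Theta\bar\psi_x=\gamma_0\psi_{\theta x}$.

As in [19], the hopping terms across the plane give a factor

$$\sum_Je^{i\mathsf e(A_0,n_J)}\chi_J\,\Theta\chi_J.$$

The $\chi_J$ are monomials in the Grassmann variables just above the plane, and the $n_J$ are integer-valued functions. The bosonic terms across the plane give

$$\exp\Big(-\tfrac12\|A^+-A^--\nabla A_0\|_2^2-\tfrac{M^2}2\|A_0\|_2^2\Big),$$

where $A^\pm$ are the spatial fields just above and below it.

Write the first Gaussian as a Fourier integral over a variable $\mathcal E$, and integrate out $A_0$. The coupling across the plane becomes $\int d\nu\,\Phi\,\Theta\Phi$, where $\Phi=e^{i(\mathcal E,A^+)}\chi_J$ and

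$$d\nu(\mathcal E,J)\propto\exp\Big(-\tfrac12\|\mathcal E\|_2^2-\tfrac1{2M^2}\|\nabla^*\mathcal E-\mathsf en_J\|_2^2\Big)d\mathcal E.$$

This is a finite positive measure.

Let $O$ be an even observable depending on the fields strictly between two such planes. Integrate $O$ against the weight of that slab, with a factor $\Theta\Phi$ at the top and a factor $\Phi$ at the bottom. The result is a bounded kernel, so it defines a Hilbert–Schmidt operator $\mathcal T_O$ on $L^2(\nu)$. It satisfies $\mathcal T_{\Theta O}=\mathcal T_O^*$.

For consecutive slabs filling the torus,

$$Z_\Lambda\langle O_1\cdots O_r\rangle_\Lambda=\operatorname{Tr}\,\mathcal T_{O_r}\cdots\mathcal T_{O_1}.\tag{6.1}$$

The antiperiodic boundary condition cancels the sign that arises on closing the trace. An empty slab of width $s$ gives $\mathcal T^s$, with $\mathcal T$ self-adjoint. Only even powers will occur.

### 6.2 The gap

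Divide each slab operator of width $s$ by $\|\mathcal T\|^s$, so that $\|\mathcal T\|=1$. Write $\operatorname{Tr}\mathcal T^s=1+\sigma(s)$.

**Lemma 6.1.** *On every torus with sides in $\{L_n,2L_n\}$,*
$$\int\det D\,d\mathbb P\ge e^{-C|\Lambda|},$$
*and $\sigma(L_n)\le e^{-cm_*L_n}$ in each direction.*

*Proof.* We use the doubling argument of [13, 14]. With three sides fixed and the fourth equal to $s$, put $\Delta(s)=2\log Z(s)-\log Z(2s)$.

Since $\sigma(2s)\le\min(\sigma(s),\sigma(s)^2)$, we have $\log(1+\sigma(s))\le\Delta(s)\le2\sigma(s)$. Therefore

$$\Delta(s)\le1\quad\Longrightarrow\quad\sigma(s)\le2\Delta(s)\quad\text{and}\quad0\le\Delta(2s)\le8\Delta(s)^2.\tag{6.2}$$

Positivity of $Z$ is also preserved when a side is doubled.

Let $\eta_n$ be $L_n^4$ times the oscillation of $|\Lambda|^{-1}\log Z_\Lambda$ over the 16 tori with sides in $\{L_n,2L_n\}$. We first estimate $\eta_0$.

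Up to a constant, the Gaussian normalization contributes $-\frac32|\Lambda|^{-1}\sum_p\log(M^2+|\hat p|^2)$. The summand is analytic in a strip of width $cM$, so this Riemann sum is within $e^{-c/\lambda}$ of its limit. The remaining factor of $Z_\Lambda$ is $\int\det D\,d\mathbb P$. By Proposition 4.2 it equals $(1+O(e^{-c/\lambda}))\int e^{-V}d\mathbb P$. Lemma 3.2 then gives $\eta_0\le e^{-c/\lambda}$.

Suppose that $\eta_n$ is small. Allow the additional side $4L_n$ in one direction after another. At each of these four stages $\Delta(L_n)\le C\eta_n$ in the direction concerned. By (6.2), $\Delta(2L_n)\le C\eta_n^2$, so the oscillation at most doubles.

Hence $\Delta(L_n)\le C\eta_n$ and $\Delta(2L_n)\le C\eta_n^2$ in every direction, whenever the other sides lie in $\{L_n,2L_n,4L_n\}$. The second bound gives $\eta_{n+1}\le C\eta_n^2$. By induction,

$$C\eta_n\le(C\eta_0)^{2^n}\le e^{-c2^n/\lambda}.$$

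As $L_n\le2^{n+1}/(\lambda m_*)$, the bound on $\sigma$ follows from (6.2).

Summing the oscillations shows that $|\Lambda|^{-1}\log\int\det D\,d\mathbb P$ stays within $1$ of its value on $\Lambda_\circ$. That value is bounded because $|V|\le C|\Lambda|$. ∎

### 6.3 Local observables

Divide a torus as in Lemma 6.1 into cubes of side $n_0$. Here $n_0\ge4$ is a power of $2$ and $2n_0$ divides $L_n$.

For an even observable $O$ inside one cube, let $|O(A)|$ be the sum of the moduli of its Grassmann coefficients. Put

$$|||O|||=\sup_A|O(A)|\exp\Big(-\tfrac{M^2}4\sum A_{\mu,x}^2\Big),$$

where the sum runs over the links of the cube.

**Lemma 6.2.** *If the $O_i$ lie in distinct cubes, then $|\langle\prod_iO_i\rangle_\Lambda|\le\prod_i\big(C^{n_0^4}|||O_i|||\big)$.*

*Proof.* Apply Hölder's inequality for Schatten norms to (6.1), in each direction in turn. This gives the chessboard estimate [20]

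$$\Big|\Big\langle\prod_iO_i\Big\rangle_\Lambda\Big|\le\prod_i\langle O_i^\sharp\rangle_\Lambda^{n_0^4/|\Lambda|},$$

where $O_i^\sharp$ has a reflected copy of $O_i$ in every cube.

The coefficient norm is submultiplicative, and that of $e^{-(\bar\psi,D\psi)}$ is at most $e^{C|\Lambda|}$. Also $\int e^{M^2\|A\|_2^2/4}d\mathbb P\le4^{|\Lambda|}$. The lower bound in Lemma 6.1 controls the denominator. ∎

**Proposition 6.3.** *Item 1 of Theorem 1.1 holds. For the photon field,*

$$|\langle A_{\mu,x}A_{\nu,0}\rangle|\le CM^{-2}e^{-cm_*|x|}.\tag{6.3}$$

*For $|x|\le L_n/2$, this correlation differs from its value on the cubic torus of side $L_n$ by at most $CM^{-2}e^{-cm_*L_n}$.*

*Proof.* Given one or two local observables, take $n_0$ at least four times their diameters. Shift the grid of cubes so that it cuts neither support.

Fix a direction of length $s=L_n$, and a slab of width $n_0$ containing an observable $O$. By (6.1), $\operatorname{Tr}(\mathcal T_O\mathcal T_O^*)^{s/2n_0}$ is $1+\sigma(s)$ times the expectation of a product of reflected copies of $O$. Lemma 6.2 therefore bounds the Schatten norm $\|\mathcal T_O\|_{s/n_0}$ independently of the torus.

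Let $\mathcal P$ be the projection on the top eigenspace of $\mathcal T^2$. It has rank one by Lemma 6.1. For even $t\le s$,

$$\|\mathcal T^{t+s}-\mathcal P\|_{s/t}\le\|\mathcal T^t-\mathcal P\|_{s/t}=\sigma(s)^{t/s}\le e^{-cm_*t}.$$

By Hölder's inequality, an empty stretch of width $t$ in (6.1) can be replaced by $\mathcal P$ with error $C_Oe^{-cm_*t}$. The same is true after that stretch is lengthened by $s$.

Taking $t\ge s/4$ shows that doubling one side changes the expectation by at most $C_Oe^{-cm_*L_n}$. Doubling the four sides in turn and summing over $n$ proves convergence.

For two observables, choose a direction of maximal separation and replace both empty stretches by $\mathcal P$. The trace factorizes, which gives (1.7).

For the photon field take $n_0=4$, and note that $|||A_{\mu,x}|||\le C/M$. The mean of $A_{\mu,x}$ vanishes because $\det D$ is even in $A$. ∎

## 7 Proof of Theorem 1.1

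The bare mass is given by Proposition 3.1, and item 1 is Proposition 6.3. In item 3, (1.10) follows from Proposition 2.3 and (1.11) from Proposition 4.2.

**The photon propagator.** Take the largest $n$ with $L_n^4\le e^{c_1/\lambda}$, and let $p$ be a momentum of the cubic torus of side $L_n$.

By Proposition 6.3, $\hat G(p)$ is within $e^{-c/\lambda}$ of its value on this torus. The normalized Fourier modes of $A$ have $L^4(\mu)$ norm at most $C/M$, because $\operatorname{Hess}\mathcal S\ge M^2/2$. So by (1.11) the torus value is within $e^{-c/\lambda}$ of $\hat G_\mu(p)$, the symbol of $G_\mu$.

By (2.12), $G_\mu\ge c$. The inverses are therefore equally close, and Corollary 5.2 gives (1.8) at these momenta.

By (6.3) and (1.5), $\hat G$ and $\hat\Pi$ are Lipschitz with constant $Cm_*^{-7}$. The momenta of the torus have spacing at most $Ce^{-c_1/4\lambda}$. For $\varepsilon_0$ small, (1.8) thus extends to all $p$. Equation (1.9) is proved in Appendix B.

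**The electron two-point function.** The Grassmann integral of $\Psi_y\bar\Psi_{y'}$ is $(\det D)\,(\mathbf q_ND^{-1}\mathbf q_N^*)(y,y')$. By Proposition 4.2, the set $\mathcal G^c$ contributes $O(e^{-c/\lambda})$ to the expectation.

On $\mathcal G$ we have $\mathbf q_ND^{-1}\mathbf q_N^*=\Gamma^{\alpha_N}-b_N$, with $\Gamma$ taken at scale $N$. The other periodic copies of $y'$ contribute $O(e^{-c/\lambda})$. So the correlation in (1.12) equals

$$\mathbb E\,\Gamma(\vartheta X_N)(y,y')-b_N\delta_{y,y'}+O(e^{-c/\lambda}).$$

Expand around $\mathbb EX_N$ as in (3.2), and use $\|\bar w_N\|_\infty\le C\varepsilon$ and (2.6). This replaces $\mathbb E\Gamma$ by $\Gamma(0)=D_N^{-1}$, with error $C\varepsilon e^{-c|y-y'|}$. Since $S^0=D_N^{-1}-b_N$, item 4 follows. ∎

## Appendix A The free block operators

Uniform locality of free block Dirac operators goes back to [12]. We give a direct proof of the version needed here. Let $q_n$ be defined like $q$, with block side $n$.

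**Lemma A.1.** *Let $\mathcal A$ be translation invariant, with $\operatorname{Re}\mathcal A\ge0$, $|\hat{\mathcal A}(p)^{-1}|\le C_0/|p|$ and $|\mathcal A(x,x')|\le C_0e^{-|x-x'|/C_0}$. Let $T=\mathcal A+b^{-1}q_n^*q_n$ with $1\le b\le2$. There are $\kappa_0,C_0'$, depending only on $C_0$, such that*

$$\|\omega(T+t)^{-1}\omega^{-1}\|\le\frac{C_0'}{t+n^{-1}},\qquad\|\mathcal A\,\omega T^{-1}\omega^{-1}\|\le C_0'\tag{A.1}$$

*for all $t\ge0$ and all weights with $\log\omega$ bounded and $\kappa_0/n$-Lipschitz. The same holds for the adjoint operators.*

*Proof.* The operator $\pi=nq_n^*q_n$ is the projection on functions that are constant on blocks. Let $g=T\psi$. Taking the real part of $(\psi,g)$ gives $\|\pi\psi\|^2\le2n\|\psi\|\|g\|$. Moreover

$$\|\nabla\psi\|\le C_0\|\mathcal A\psi\|\le C_0\big(\|g\|+n^{-1}\|\pi\psi\|\big).$$

The Poincaré inequality on blocks gives $\|\psi\|\le\|\pi\psi\|+C_0n\|\nabla\psi\|$. Together these three bounds yield $\|\psi\|\le C_0'n\|g\|$.

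Since $\operatorname{Re}T\ge0$, we have $\|(T+t)\psi\|^2\ge\|T\psi\|^2+t^2\|\psi\|^2$. The same bounds hold for $T^*$. This proves the first inequality for $\omega=1$.

By the Schur test, $\|\omega T\omega^{-1}-T\|\le C_0'\kappa_0/n$. A Neumann series then gives the general case. The second inequality follows from $\|\mathcal A-\omega T\omega^{-1}\|\le C_0'/n$. ∎

Unbounded weights are handled below by monotone convergence.

*Proof of Lemma 2.1.* **(a)** Lemma A.1 applies to $D_0$, because $|\hat D_0(p)^{-1}|\le1/\max(m,|\hat p|)$. For $h\ge1$ and $n=\ell^h$, iterating (2.1) gives

$$D_h^{-1}=b_h+q_nD_0^{-1}q_n^*,\qquad D_h=b_h^{-1}-b_h^{-2}\,q_n(D_0+b_h^{-1}q_n^*q_n)^{-1}q_n^*.\tag{A.2}$$

The first formula gives $\operatorname{Re}D_h\ge0$. The second, with (A.1), gives exponential decay with absolute constants. In Fourier space,

$$\hat D_h(p)^{-1}=b_h+\sum_{|l|_\infty<n/2}u_l(p)\Big[n\hat D_0\Big(\frac{p+2\pi l}n\Big)\Big]^{-1},\qquad u_l(p)=\prod_\mu\frac{\sin^2(p_\mu/2)}{n^2\sin^2\big((p_\mu+2\pi l_\mu)/2n\big)}.\tag{A.3}$$

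Here $\sum_lu_l=1$ and $u_0(p)=1-O(|p|^2)$. Hence $|\hat D_h(p)^{-1}|\le2+\min(C_0/|p|,\,1/(\ell^hm))$.

So Lemma A.1 applies to every $D_h$ with absolute constants, and (A.1) holds for $T_h$ with $n=\ell$. For $T_N=D_N$ we have $\|T_N^{-1}\|\le2\ell$ directly, and the rest of the proof of Lemma A.1 is unchanged. We fix $10\kappa$ below all the absolute decay rates obtained so far.

The logarithm

$$Y_h=\int_0^\infty(1+t)^{-1}(T_h-1)(T_h+t)^{-1}dt$$

has the stated decay by (A.1). On a torus, $\det(T_h+t)$ is real and non-zero for all $t\ge0$, so it is positive.

**(b)** Take $\omega(x)=e^{10\kappa|x/\ell-y|}$, and apply (A.1) to $q^*\delta_y$, which has norm $\ell^{-1/2}$. We obtain

$$\|\omega H^0(\cdot,y)\|_2\le C_0\ell^{1/2},\qquad\|\nabla(\omega H^0(\cdot,y))\|_2+\|\omega\nabla H^0(\cdot,y)\|_2\le C_0\ell^{-1/2}.$$

The same bounds hold for $\bar H^0$. The Sobolev inequality $\|\psi\|_4\le C_0\|\nabla\psi\|_2$ on $\mathbb Z^4$ gives the bound on $g_y$.

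Next write $(\bar H^0rH^0)(y,y')=\sum_zF(z)[r(0,z)]$, where $F(z)[u]=\sum_x\bar H^0(y,x)\,u\,H^0(x+z,y')$. After one summation by parts, the gradient bounds show that the second differences of $F$ are at most

$$C_0\ell^{-1}e^{-10\kappa(|y-y'|-|z|/\ell)}.$$

The zeroth and first moments of $r$ vanish, so we may subtract from $F$ its first-order Taylor polynomial at $z=0$. The remainder costs a factor $C_0|z|^2$, and the sum over $z$ converges because $\ell>20$.

**(c)** In the second formula of (A.2), add $\zeta D_0+\tau/n$ to $D_0$. By (A.1), the weighted Neumann series converges on a polydisc of absolute radius. Cauchy's estimates give the bounds on $w_h[\zeta,\tau]$ and its derivatives. The case $h=0$ is immediate.

Put $\nu=(1+\zeta)\ell^hm+\tau$. By (A.3) and analytic continuation, the symbol of $D_h+w_h[\zeta,\tau]$ is

$$\frac\nu{1+b_h\nu}+\frac{1+\zeta}{(1+b_h\nu)^2}\;i\sum_\mu\gamma_\mu p_\mu+O(|p|^2).\tag{A.4}$$

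For a symmetric kernel, the reflections force $\hat w(0)$ to be scalar and $\partial_\mu\hat w(0)$ to be a multiple of $\gamma_\mu$. Permutations and conjugation then give

$$\hat w(p)=s_0+is_1\sum_\mu\gamma_\mu p_\mu+O(|p|^2),\qquad s_0,s_1\in\mathbb R.$$

Consider the map from $(\zeta,\tau)$ to the two coefficients in (A.4). Its Jacobian at $0$ is uniformly invertible, because $\ell^hm\le1$ and $b_h\le2$. The inverse function theorem gives the decomposition. ∎

## Appendix B The non-interacting bubble

We prove (1.9), the classical one-loop asymptotics, with an error uniform in $m$.

Let $I(k,p)$ be the integrand in (1.5). Since $I(k,0)=-\partial_\mu\partial_\nu\log\det\hat D_0(k)$, its integral vanishes. The identity $\gamma_5\hat D_0(k)\gamma_5=\hat D_0(-k)$ shows that $\hat\Pi$ is even. We may therefore subtract from $I(k,p)$ its first-order Taylor polynomial in $p$.

Put $\rho=\max(|p|,m)$, and use $|\partial^jS(k)|\le C(|k|+m)^{-1-j}$. The region $|k|\le\rho$ contributes $O(|p|^2)$. If $|p|\ge m$, this follows by bounding the terms separately. If $|p|\le m$, it follows from the Taylor remainder.

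On $|k|>\rho$ we keep only the term of second order in $p$. The error is at most $C|p|^3\int_{|k|>\rho}|k|^{-5}d^4k=O(|p|^2)$.

In that term we replace $\hat D_0(k)$ by $i\sum_\mu\gamma_\mu k_\mu$. The error is at most $C|p|^2\int_{|k|>\rho}(|k|^{-3}+m|k|^{-5})\,d^4k=O(|p|^2)$, the integral being over the Brillouin zone.

With $n=k/|k|$, what remains of the integrand is

$$\frac4{|k|^4}\Big[\tfrac14\delta_{\mu\nu}|p|^2-\tfrac12p_\mu p_\nu+(2n_\mu n_\nu-\delta_{\mu\nu})\big((n\cdot p)^2-\tfrac12|p|^2\big)\Big].$$

The spherical means of $n_\mu n_\nu$ and $n_\mu n_\nu(n\cdot p)^2$ are $\delta_{\mu\nu}/4$ and $(\delta_{\mu\nu}|p|^2+2p_\mu p_\nu)/24$. So the bracket has mean $\frac13(\delta_{\mu\nu}|p|^2-p_\mu p_\nu)$.

Finally, $\int_{|k|>\rho}(2\pi)^{-4}|k|^{-4}d^4k=\frac1{8\pi^2}\log\rho^{-1}+O(1)$. This gives the coefficient $\frac43\cdot\frac1{8\pi^2}=\frac1{6\pi^2}$. Replacing $p$ by $\hat p$ costs $O(|p|^2)$, and (1.9) follows. ∎
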